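\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\fib}{\operatorname{fib}}
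\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Intersection cochains and stratified homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We show that the intersection cochains of a singular space, taken for all perversities and with their $E_\infty$ product, determine its stratified homotopy type. Two compact normal PL pseudomanifolds with nilpotent strata and homotopy links are stratified homotopy equivalent if and only if their algebras of integral intersection cochains are quasi-isomorphic. Over the rationals we obtain an equivalence between the homotopy theory of normal stratified spaces with simply connected strata and that of an explicit class of perverse commutative algebras. These results extend the theorems of Mandell and Sullivan to intersection cohomology.
\end{abstract}

\section{Introduction}

On a closed oriented manifold one can multiply cohomology classes by cupping cochains, by intersecting cycles, by wedging forms, or by multiplying sections of sheaves. All four methods give the same ring, and this ring remembers only a small part of the manifold. The product becomes a strong invariant when it is kept at the level of cochains. Sullivan \cite{Su} showed that the rational homotopy theory of nilpotent spaces of finite type is equivalent to a homotopy theory of commutative differential graded algebras (cdgas). Mandell \cite{M1,M2} showed that two such spaces are weakly equivalent if and only if their integral cochains are quasi-isomorphic as $E_\infty$ algebras.

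For a stratified pseudomanifold $X$, the products that lead to Poincar\'e duality are those of Goresky and MacPherson \cite{GM1,GM2}. There is now a complex for each perversity $p$, namely the derived sections $A(X)_p$ of the Deligne sheaf $\cP_p$, and multiplication adds perversities:
$$A(X)_p\otimes A(X)_q\to A(X)_{p+q}.$$
Friedman and McClure \cite{FM} proved that, on cohomology with field coefficients, this product agrees with the singular cup product, with the PL intersection product, and with the wedge product of perverse forms, whenever these are defined. Their results hold for general perversities, that is, for arbitrary integer-valued functions on the set of singular strata. So the first statement of the previous paragraph extends to singular spaces.

It is natural to ask whether the others do. Goresky \cite{Go} asked in 1984 for an analogue of Sullivan's theory in intersection homology. Chataur, Saralegi-Aranguren, and Tanr\'e \cite{CST1} built the passage from spaces to algebra, including perverse minimal models, and Chataur and Cirici \cite{CC} constructed $E_\infty$ structures on the Deligne sheaves. Meanwhile a homotopy theory of stratified spaces was developed \cite{HA,Do,DW,BGH}. To our knowledge there has been no theorem leading back from the algebra to the spaces. Our purpose is to prove such theorems, both integrally and rationally.

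The paper is organized as follows.

\paragraph{Preliminary material.} Section \ref{S: background} recalls stratified homotopy types. If $P$ is the poset of strata of $X$, then each chain $I\subset P$ has a \emph{homotopy link} $L_I(X)$. For $I=\{s\}$ this is the stratum $s$, and for $I=\{s<t\}$ it is the space of paths that start in $s$ and pass at once into $t$. The diagram $L(X)$ of all these spaces encodes the stratified homotopy type. In Section \ref{S: deligne} we make the complexes $A(X)_p$ into a \emph{perverse algebra} $A(X)$, by which we mean an $E_\infty$ algebra filtered by the ordered group of all perversities. We also show that this structure is unique.

\paragraph{Recovering the links.} Suppose that $X$ is normal and has one singular stratum $S$, with homotopy link $L$. Then
$$A(X)_{-1}=C^*(X,S),\qquad A(X)_0=C^*(X),\qquad A(X)_p=C^*(X-S)\ \text{ for }p\gg0.$$
The filtration is constant in negative degrees, so its bottom term behaves as an ideal of the whole filtered algebra. Dividing by this ideal, that is, completing the filtration, yields the algebra map $C^*(S)\to C^*(L)$. In general there is one filtration for each singular stratum, and in Section \ref{S: links} we combine their completions and colimits to prove the following.

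\begin{theorem}\label{T: links}
There is a functor $C$ from perverse algebras to diagrams of $E_\infty$ algebras, depending only on $P$, such that for every normal stratified homotopy type $\X$ over $P$ there is a natural equivalence of diagrams
$$C(A(\X))\simeq C^*(L(\X)).$$
\end{theorem}

\paragraph{Integral homotopy type.} We call $X$ \emph{nilpotent} if every component of every $L_I(X)$ is a nilpotent space. It is enough to check this for the strata and the links of pairs of strata. Examples include projective complete intersections of dimension at least three with isolated singularities, and complete toric varieties stratified by orbits. Our main result is proved in Section \ref{S: integral}.

\begin{theorem}\label{T: integral}
Let $X$ and $Y$ be compact, connected, normal, nilpotent PL stratified pseudomanifolds whose strata are indexed by the same poset $P$. Then $X$ and $Y$ are stratified homotopy equivalent over $P$ if and only if the perverse algebras $A(X;\Z)$ and $A(Y;\Z)$ are quasi-isomorphic.

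More precisely, every map of perverse algebras $\phi:A(Y;\Z)\to A(X;\Z)$ determines a stratified homotopy class of maps $\epsilon(\phi):X\to Y$. We have $\epsilon(A(f))=[f]$ for every stratified map $f$, and $\epsilon(\phi)$ is a stratified homotopy equivalence whenever $\phi$ is a quasi-isomorphism.
\end{theorem}

\begin{corollary}\label{C: whitehead}
For $X$ and $Y$ as above, two stratified maps $X\to Y$ are stratified homotopic if and only if they induce homotopic maps of perverse algebras. A stratified map is a stratified homotopy equivalence if and only if it induces an isomorphism on integral intersection cohomology for every perversity.
\end{corollary}

\paragraph{Rational homotopy theory.} The proof of Theorem \ref{T: integral} uses only the perversities whose values are negative, zero, or large. To obtain an equivalence of homotopy theories one must also understand the intermediate ones. In Section \ref{S: algebras} we translate the Deligne sheaf axioms into conditions on a perverse algebra over a field, and we prove that $C$ is fully faithful on the resulting class of \emph{Deligne algebras}. Section \ref{S: rational} deduces the following answer to Goresky's question. The finiteness and connectivity conditions in the statement are spelled out in Definition \ref{D: rational}.

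\begin{theorem}\label{T: rational}
The functor $A(-;\Q)$ is a contravariant equivalence from the $\infty$-category of rational stratified homotopy types over $P$ to the $\infty$-category of Deligne algebras of Sullivan type. The latter is a full subcategory of the perverse algebras over $\Q$.
\end{theorem}

\begin{corollary}\label{C: maps}
Let $X$ and $Y$ be as in Theorem \ref{T: integral}, with simply connected strata, and let $k$ be $\Q$ or $\Fb_p$. Then
$$\Map(A(Y;k),A(X;k))\simeq \Map(L(X),L(Y)_k),$$
where $L(Y)_k$ is obtained by rationalizing or $p$-completing each homotopy link.
\end{corollary}

\paragraph{Appendix.} To pass from cochains to spaces we need Mandell's integral theorem in a form that applies to diagrams. We prove this form in Appendix \ref{S: appendix}, following his method.

\paragraph{A note about hypotheses.} Intersection cohomology does not distinguish a space from its normalization, so normality is needed. Homology spheres show that nilpotence cannot simply be dropped, even for manifolds. Example \ref{E: negative} shows that the nonnegative perversities, which include all the classical ones, do not suffice. We do not determine which Deligne algebras come from pseudomanifolds rather than from general stratified spaces. That is a surgery problem, for which Poincar\'e duality is a necessary condition.

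\paragraph{Other related work.} The convolution product on perverse complexes is due to Hovey \cite{Ho}. Completion of filtered objects is treated by Gwilliam and Pavlov \cite{GP}. The formula for $C$ is modeled on Beilinson's adeles \cite{Be}, and the reconstruction of a sheaf from iterated restrictions to strata is developed in general in \cite{AMR}. The passage from cochain algebras to individual spaces is entirely due to Sullivan and Mandell.

\section{Conventions and some background}\label{S: background}

The ground ring $R$ is $\Z$ or a field, and we usually omit it from the notation. We use the language of $\infty$-categories \cite{HA}, and all limits, colimits, and tensor products are derived. Complexes are indexed cohomologically, and $D(R)$ is the derived $\infty$-category. An \emph{algebra} is a commutative algebra object. Thus an algebra in $D(R)$ is an $E_\infty$ algebra, or a cdga if $R=\Q$, and equivalences are quasi-isomorphisms. The zero algebra is terminal. For a space $Y$ we write $C^*(Y)=\lim_YR$ for its cochain algebra.

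\subsection{Stratified homotopy types}

Fix a finite poset $P$ with greatest element $u$, and put $\Sigma=P-\{u\}$. Let $\sd_+P$ be the poset of chains in $P$, ordered by inclusion, and let $\sd P$ be the poset of nonempty chains. We write $s<I$ if $s$ is less than every element of the chain $I$, and then we abbreviate $\{s\}\cup I$ to $sI$.

A \emph{stratified homotopy type} over $P$ is an $\infty$-category $\X$ with a conservative functor $\X\to P$. For $V\subset P$, let $j_V:\X_V\to\X$ be the inclusion of the preimage of $V$. The fibers $\X_s$ are spaces, called the strata. The homotopy link $L_I(\X)$ is the space of sections of $\X\to P$ over $I$. By \cite[Section 2.7]{BGH}, the functor $\X\mapsto L(\X)$ is an equivalence onto the diagrams of spaces on $(\sd P)^{op}$ that satisfy the Segal condition
\begin{equation}\label{E: segal}
L_{I\cup J}\simeq L_I\times_{L_t}L_J\qquad\text{whenever }\max I=t=\min J.
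\end{equation}
The \emph{local link} of $x\in\X_s$, for $s\in\Sigma$, is the classifying space of the category of noninvertible arrows out of $x$. We call $\X$ \emph{normal} if all local links are connected (in particular nonempty). We say that $\X$ has \emph{finite type} if each $L_I(\X)$ has finitely generated integral homology in each degree.

A \emph{sheaf} on $\X$ is an object of $\Sh(\X)=\Fun(\X,D(R))$. The tensor product and truncations are taken pointwise, and $\Gamma$ denotes the limit over $\X$. Restriction $j_V^*$ has a right adjoint $j_{V*}$. The functor $T_s=j_{s*}j_s^*$ is a lax symmetric monoidal localization, given by
\begin{equation}\label{E: T}
(T_sF)(x)=\lim_{(x\to y),\ y\in\X_s}F(y).
\end{equation}
For $I=\{s_0<\dots<s_k\}$ put $T_I=T_{s_0}\cdots T_{s_k}$. Iterating \eqref{E: T}, and iterating the usual gluing of an open and a closed subset, gives
\begin{equation}\label{E: descent}
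\Gamma(T_IF)\simeq\Gamma(L_I(\X);F),\qquad F\simeq\lim_{I\in\sd P}T_IF.
\end{equation}
In the first formula $F$ is pulled back along the last vertex $L_I(\X)\to\X_{s_k}$.

Let $X$ be a compact, connected, normal stratified pseudomanifold and let $P$ be its poset of strata. Its exit path category $\X$ is a normal stratified homotopy type \cite[Section A.6]{HA}, whose local links are the usual links. We write $L(X)$ for $L(\X)$. Sheaves on $\X$ are the same as constructible complexes on $X$ \cite[Section A.9]{HA}, \cite{PT}. Since derived pushforward from a union of strata preserves constructibility, it corresponds to $j_{V*}$.

If $X$ is PL, then each $L_I(X)$ has the homotopy type of a finite complex. For PL spaces we also use the following theorem of Douteau and Waas \cite{Do,DW}: for triangulable conically stratified spaces $X$ and $Y$ over $P$, the stratified homotopy classes of stratum-preserving maps $X\to Y$ correspond bijectively, and compatibly with composition, to the homotopy classes of maps of diagrams $L(X)\to L(Y)$.

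\subsection{Perverse algebras}\label{S: perverse}

Let $\Pi=\Z^\Sigma$ be the ordered group of perversities, with standard basis $e_s$. For $K\subset \Sigma$, we write $p[K\mapsto n]$ for the result of changing the values of $p$ on $K$ to $n$. Give $\Fun(\Pi,D(R))$ the convolution product
$$(F\otimes G)_p=\colim_{q+r\le p}F_q\otimes G_r.$$
A \emph{perverse algebra} is an algebra for this product, or equivalently a lax symmetric monoidal functor $\Pi\to D(R)$. Everything in this subsection applies equally with $\Sh(\X)$ in place of $D(R)$.

Say that $F$ is \emph{constant in $s$} if all the maps $F_p\to F_{p+e_s}$ are equivalences. Define
$$(\ell_sF)_p=\colim_n F_{p+ne_s},\qquad (c_sF)_p=\cofib\Big(\lim_nF_{p-ne_s}\to F_p\Big).$$
The functor $\ell_s$ is the localization onto the objects constant in $s$, and it is given by tensoring with an idempotent algebra. The completion $c_s$ is the localization that kills the objects constant in $s$, and these form a tensor ideal. Both localizations are therefore lax symmetric monoidal, and they act on perverse algebras \cite[Proposition 2.2.1.9]{HA}. The fiber of $F\to c_sF$ is constant in $s$, so
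\begin{equation}\label{E: fracture}
F\simeq \ell_sF\times_{\ell_sc_sF}c_sF.
\end{equation}
For $K\subset P$, let $\ell_K$ and $c_K$ be the composites over all $s\in K\cap\Sigma$. These are again localizations, and they depend functorially on $K$.

Call $F$ \emph{bounded} if $F_{p-e_s}\to F_p$ is an equivalence whenever $p(s)<0$. In that case $(c_sF)_p$ vanishes for $p(s)<0$, and
$$(c_sF)_p=\cofib(F_{p[s\mapsto-1]}\to F_p)\qquad\text{for }p(s)\ge-1.$$
Hence the operations preserve boundedness, and on bounded objects the operations belonging to different elements of $\Sigma$ commute.

\begin{definition}
For a nonempty chain $I$ put $K(I)=\{s\in\Sigma: s\not\ge\max I\}$, and put $K(\emptyset)=\emptyset$. For a perverse algebra $A$ define
$$A^I=\ell_{K(I)}\,c_I\,A,\qquad C_IA=(A^I)_0.$$
\end{definition}

Since $K(I)$ increases with $I$, the algebras $C_IA$ form a diagram on $\sd_+P$. We let $CA$ be its restriction to $\sd P$. The empty chain provides a natural map $A_0\to\lim CA$. The functor $C$ preserves pullbacks, because it is built from exact functors.

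\section{The Deligne sheaves as an algebra}\label{S: deligne}

Let $\Sh^{\le p}\subset\Sh(\X)$ consist of the sheaves whose values on $\X_s$ lie in degrees $\le p(s)$, for all $s\in\Sigma$. Let $\cS\subset\Fun(\Pi,\Sh(\X))$ consist of the objects $F$ with $F_p\in\Sh^{\le p}$ for all $p$. This subcategory is the connective part of a t-structure. It contains the unit and is closed under convolution. Its inclusion therefore has a lax symmetric monoidal right adjoint $\tau$, which is also right adjoint to the inclusion on algebras.

An object $G$ is right orthogonal to $\cS$ exactly when each $G_p$ is right orthogonal to $\Sh^{\le p}$. For one direction, test on objects freely generated in a single perversity. For the other, note that $\Map(F,G)$ is a limit of spaces $\Map(F_p,G_q)$ with $p\le q$. It follows that $(\tau F)_p$ is the coreflection of $F_p$ into $\Sh^{\le p}$.

\begin{definition}
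Regard $j_{u*}R$ as a perverse algebra of sheaves that is constant in every $s$. Put
$$\cP=\tau(j_{u*}R),\qquad A(\X)=\Gamma(\cP).$$
\end{definition}

The next lemma identifies $\cP_p$ with Deligne's construction; compare \cite[Section 1.4]{BBD}. In it we allow the value $p(s)=\infty$, meaning that no condition is imposed on $\X_s$.

\begin{lemma}\label{L: deligne}
Let $z\in\Sigma$ be minimal, let $V=P-\{z\}$, and let $\cP'_p$ be the sheaf defined as above for $\X_V$. Then
$$\cP_p\simeq\fib\big(j_{V*}\cP'_p\to j_{z*}\tau_{>p(z)}j_z^*j_{V*}\cP'_p\big).$$
Moreover:
\begin{enumerate}
\item $\cP_p$ lies in degrees $\ge0$, the perverse algebra $\cP$ is bounded, and $j_s^*\cP_p$ depends only on the values of $p$ on $P_{\ge s}$.
\item If $\X$ is normal, the unit $R\to\cP_0$ is an equivalence.
\item $(\ell_K\cP)_p\simeq\cP_{p[K\mapsto\infty]}$, and $A(\X)^I\simeq\Gamma(\cP^I)$.
\end{enumerate}
\end{lemma}

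\begin{proof}
The displayed fiber restricts to $\cP'_p$ on $\X_V$ and to $\tau_{\le p(z)}j_z^*j_{V*}\cP'_p$ on $\X_z$, so it lies in $\Sh^{\le p}$. If $M\in\Sh^{\le p}$, the space of maps from $M$ to the last term is contractible, while
$$\Map(M,j_{V*}\cP'_p)=\Map(j_V^*M,\cP'_p)=\Map(M,j_{u*}R).$$
This proves the formula. Statements 1 and 2 follow by induction on $P$. For 2, use that the value of $j_{V*}R$ at $x\in\X_z$ is the cochain complex of the local link.

For 3, consider maps whose cofiber lies in degrees $>n$. They are closed under composition and are preserved by restriction, pushforward, truncation, and $\Gamma$. By induction, $\cP_{p[K\mapsto n]}\to\cP_{p[K\mapsto\infty]}$ is such a map. So the colimit defining $\ell_K\cP$ is as stated, and it commutes with $\Gamma$. The completions are finite colimits, by boundedness.
\end{proof}

\begin{proposition}\label{P: unique}
Let $\cB$ be an algebra in $\cS$ whose restriction to $\X_u$ is the constant perverse algebra $R$. Then the space of algebra maps $\cB\to\cP$ is contractible. If each $\cB_p$ is equivalent as a sheaf to $\cP_p$, then this map is an equivalence.
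\end{proposition}

\begin{proof}
By adjunction, $\Map(\cB,\cP)=\Map(\cB,j_{u*}R)=\Map(R,R)$. The last space is contractible, since the constant perverse algebra $R$ is a localization of the unit. The same adjunctions show that restriction to $\X_u$ identifies the endomorphisms of the sheaf $\cP_p$ with those of $R$. Hence an endomorphism of $\cP_p$ that is invertible on $\X_u$ is invertible.
\end{proof}

If $f:\X\to\Y$ is a map over $P$, the proposition applies to the pullback of the algebra $\cP$ of $\Y$. The resulting contractible choices make $A$ a contravariant functor.

For a pseudomanifold $X$, Lemma \ref{L: deligne} shows that $\cP_p$ is the Deligne sheaf for the general perversity $p$ \cite{Fr}. The product restricts to multiplication on the regular stratum, so it is the Goresky--MacPherson pairing. By \cite{FM}, over a field the cohomology of $A(X)$ is singular intersection cohomology, indexed by the complementary perversities, with its cup product. Over $\Z$ it is the blown-up intersection cohomology \cite{CST2}. By Proposition \ref{P: unique}, every sheaf of perverse algebras that models the Deligne sheaves and their product on the regular stratum gives the same $A(X)$.

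\section{Recovering the links}\label{S: links}

We first show that completing $\cP$ at $s$ amounts to restricting it to the stratum $s$, provided that nothing is truncated outside $P_{\ge s}$.

\begin{lemma}\label{L: one step}
Let $s\in\Sigma$, and suppose that $p(s)\ge-1$ and that $p=\infty$ on $K(\{s\})$. Then the map
$$\cP_p\to\cofib(\cP_{p[s\mapsto-1]}\to\cP_p)$$
exhibits its target as $T_s\cP_p$.
\end{lemma}

\begin{proof}
Put $V=P_{\ge s}$. By Lemma \ref{L: deligne}, both $\cP_p$ and $\cP_{p[s\mapsto-1]}$ are pushed forward from $\X_V$. On $\X_V$ they agree away from the closed stratum $\X_s$, and the second vanishes on $\X_s$. So the cofiber on $\X_V$ is $j_{s*}j_s^*\cP_p$. Now apply $j_{V*}$.
\end{proof}

\begin{proposition}\label{P: adeles}
If $I$ is a chain, possibly empty, and $s<I$, then the map $\cP^I\to\cP^{sI}$ exhibits its target as $T_s\cP^I$. Consequently $\cP^I\simeq T_I\cP$ as perverse algebras.
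\end{proposition}

\begin{proof}
Suppose that $I$ is empty. If $s=u$, then $\cP^{\{u\}}=\ell_\Sigma\cP=j_{u*}R=T_u\cP$. If $s\in\Sigma$, then $\cP\to\ell_{K(\{s\})}\cP$ is an equivalence on $\X_s$, and Lemma \ref{L: one step} applies to its target.

Suppose that $I$ is nonempty, so that $K(sI)=K(I)$. If $\max I\in\Sigma$ and $p(\max I)<0$, both sides vanish in perversity $p$. Otherwise $\cP^I_p$ is the total cofiber of a cube of sheaves $\cP_q$, each with $q=\infty$ on $K(I)-I$. This set contains $s$. It also contains $K(\{s\})$, since $t\not\ge s$ implies both $t\not\ge\max I$ and $t\notin I$. We obtain $\cP^{sI}_p$ by replacing each $\cP_q$ with $\cofib(\cP_{q[s\mapsto-1]}\to\cP_q)$. The result follows from Lemma \ref{L: one step} and the exactness of $T_s$.
\end{proof}

It remains to identify the maps between these algebras coherently. Define a \emph{link system} on $\X$ to be a functor $E$ from $\sd_+P$ to algebras in $\Sh(\X)$ such that $E_\emptyset=R$ and, whenever $s<I$, the map $E_I\to E_{sI}$ exhibits its target as $T_sE_I$.

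\begin{lemma}\label{L: systems}
Let $f:\X\to\Y$ be a map over $P$, and let $E$ and $E'$ be link systems on $\X$ and $\Y$. Then the space of maps of diagrams of algebras $f^*E'\to E$ is contractible.
\end{lemma}

\begin{proof}
We prove this for the restrictions of the diagrams to $\sd_+V$, by induction on upward closed subsets $V\subset P$. For $V=\emptyset$ it holds because $R$ is the initial algebra.

Suppose that $z$ is minimal in $V$, and put $Q=\sd_+(V_{>z})$. The nerve of $\sd_+V$ is obtained from that of $\sd_+(V-\{z\})$ by attaching $Q\times[1]$ along $Q\times\{0\}$, where $(I,1)$ corresponds to $zI$. To extend a given map, we must therefore factor a map of $Q$-diagrams $f^*E'_I\to E_{zI}$ through $f^*E'_I\to f^*E'_{zI}$. The latter map is an equivalence on $\X_z$, and $E_{zI}$ is $T_z$-local. So the space of factorizations is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: links}]
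By Proposition \ref{P: adeles} and Lemma \ref{L: deligne}(2), the algebras $(\cP^I)_0$ form a link system. By Lemma \ref{L: deligne}(3), their global sections form the diagram $C(A(\X))$.

A second link system is given by
$$E_I(x)=C^*(L_I(\X_{x/})),$$
where $\X_{x/}$ is the category of arrows out of $x$. Indeed, for $s<I$, a point of $L_{sI}(\X_{x/})$ is an arrow $x\to y$ with $y\in\X_s$ together with a point of $L_I(\X_{y/})$. So $E_{sI}=T_sE_I$ by \eqref{E: T}. For nonempty $I$, the natural map
$$\colim_{x\in\X^{op}}L_I(\X_{x/})\to L_I(\X)$$
is an equivalence. Its fiber over a section with first vertex $y$ is the classifying space of $\X_{/y}$, which is contractible. Hence $\Gamma(E_I)\simeq C^*(L_I(\X))$, naturally in $I$ and $\X$.

By Lemma \ref{L: systems}, the forgetful functor from stratified homotopy types equipped with a link system to stratified homotopy types is an equivalence. Our two constructions are sections of this functor, so they are naturally equivalent.
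\end{proof}

\section{Integral homotopy type}\label{S: integral}

For a space $Y$ and a commutative ring $S$, put
$$Y(S)=\Map(C^*(Y;\Z),S),$$
the space of maps of $E_\infty$ $\Z$-algebras. There is a natural map $\eta:Y\to Y(\Z)$. In this section a \emph{nilpotent space of finite type} may have finitely many components. For such a space, $Y\to Y(\Fb_p)$ is the $p$-completion of each component \cite{M1}. The following proposition is proved in Appendix \ref{S: appendix}.

\begin{proposition}\label{P: retraction}
On the $\infty$-category of nilpotent spaces of finite type there is a natural transformation $r:Y(\Z)\to Y$ with $r\eta\simeq\mathrm{id}$. For each prime $p$, the composite of $r$ with $Y\to Y(\Fb_p)$ is homotopic to the map induced by $\Z\to\Fb_p$.
\end{proposition}

\begin{theorem}\label{T: abstract integral}
Let $\X$ and $\Y$ be normal, nilpotent stratified homotopy types of finite type over $P$. The map
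$$A:\Map(\X,\Y)\to\Map(A(\Y;\Z),A(\X;\Z))$$
has a left homotopy inverse $\epsilon$, which takes equivalences to equivalences.
\end{theorem}

\begin{proof}
By Theorem \ref{T: links}, a map $\phi:A(\Y;\Z)\to A(\X;\Z)$ induces a map of diagrams of algebras $C^*(L(\Y))\to C^*(L(\X))$. Its adjoint is a map of diagrams of spaces $L(\X)\to L(\Y)(\Z)$. Composing with $r$ gives a map $L(\X)\to L(\Y)$, and hence a map $\epsilon(\phi):\X\to\Y$. If $\phi=A(f)$, the adjoint is $\eta\circ L(f)$, by the naturality in Theorem \ref{T: links}. So $\epsilon A\simeq\mathrm{id}$.

Suppose that $\phi$ is an equivalence, and fix $I$ and $p$. By Proposition \ref{P: retraction}, the composite
$$L_I(\X)\xrightarrow{\epsilon(\phi)}L_I(\Y)\to L_I(\Y)(\Fb_p)$$
is homotopic to the $p$-completion map of $L_I(\X)$ followed by the equivalence induced by $C_I\phi$. Thus $\epsilon(\phi)$ induces an isomorphism on the mod $p$ homology of each link, for every $p$. The integral homology groups are finitely generated, so it induces an isomorphism on them as well. A homology equivalence of nilpotent spaces is an equivalence \cite{Dr}. Hence $\epsilon(\phi)$ is an equivalence on every link, and so it is an equivalence.
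\end{proof}

\begin{proof}[Proof of Theorem \ref{T: integral} and Corollary \ref{C: whitehead}]
Apply Theorem \ref{T: abstract integral} to the exit path categories. The theorem of Douteau and Waas converts maps and equivalences of link diagrams into stratified maps and stratified homotopy equivalences. This proves the theorem, and the corollary follows from $[f]=\epsilon(A(f))$.
\end{proof}

\begin{example}\label{E: negative}
The manifolds $S_1=S^3\times S^3\times S^3$ and $S_2=\#_3(S^3\times S^6)$ have different cohomology rings, but they split stably into the same wedge of spheres. Embed them in a sphere $S^N$ with $N$ large, and let $X_i$ be $S^N$ with the single singular stratum $S_i$. The spaces $X_i$ satisfy the hypotheses of Theorem \ref{T: integral}, and they are not stratified homotopy equivalent.

Put $c=N-9$ and $U_i=S^N-S_i$. Then $\cP_p=R$ for $0\le p<c-1$, and $\cP_p=j_{u*}R$ for $p\ge c-1$. By the argument of Proposition \ref{P: unique}, the part of $A(X_i)$ in perversities $p\ge0$ is determined by the algebra map $C^*(S^N)\to C^*(U_i)$. The complements $U_1$ and $U_2$ lie in the stable range, so they are homotopy equivalent by Spanier--Whitehead duality. Both inclusions into $S^N$ are null-homotopic. So the nonnegative parts of $A(X_1)$ and $A(X_2)$ are equivalent.
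\end{example}

\section{Deligne algebras}\label{S: algebras}

In this section $R$ is a field. The first condition below says that, once the strata below $s$ are accounted for, the behavior along $s$ depends only on the strata above $s$. The second expresses the truncation axioms.

\begin{definition}\label{D: deligne algebra}
A \emph{Deligne algebra} over $P$ is a bounded perverse algebra $A$ with the following properties.
\begin{enumerate}
\item[(D1)] If $s,t\in\Sigma$ are incomparable and $J\subset P_{<s}$, then $\ell_{P_{<s}}c_Jc_sA$ is constant in $t$.
\item[(D2)] For every chain $I$ with greatest element $t\in\Sigma$, the algebra $C_IA$ has no cohomology in negative degrees. For every $p$, the $C_IA$-module
$$\cofib(A^I_{p-e_t}\to A^I_p)$$
is a finite iterated extension of copies of $(C_IA)[-p(t)]$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P: is deligne}
Suppose that $\X$ is normal, that its strata are simply connected, and that each $H^i(L_I(\X);R)$ is finite dimensional. Then $A(\X)$ is a Deligne algebra.
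\end{proposition}

\begin{proof}
For (D1), put $V=P-P_{<s}$. If $p$ takes only the values $-1$ and $\infty$ on $P_{<s}$, then Lemma \ref{L: deligne} shows that $\cP_p$ is obtained from $j_V^*\cP_p$ by a sequence of pushforwards and extensions by zero. This is an exact functor that depends only on those values. Since $s$ is minimal in $V$, the restriction of $c_s\cP$ to $\X_V$ is $j_{s*}j_s^*\cP$, which is constant in $t$. Finally, $\ell_{P_{<s}}c_Jc_s\cP$ is a total cofiber of images of this object under the exact functors just described.

For (D2), Proposition \ref{P: adeles} gives $A(\X)^I=\Gamma(T_I\cP)$. The cofiber of $j_t^*\cP_{p-e_t}\to j_t^*\cP_p$ is $\mathcal H[-p(t)]$ for a local system $\mathcal H$ on $\X_t$, and $\mathcal H$ is constant because $\X_t$ is simply connected. If $\mathcal H$ has finite rank $m$, the module in (D2) is the sum of $m$ copies of $\Gamma(T_IR)[-p(t)]$, as required.

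We check that all the cohomology sheaves of $j_t^*\cP_p$ have finite rank, by descending induction on $t$. Before truncation, the value at $x\in\X_t$ is the complex of sections of $\cP_p$ over the category of noninvertible arrows out of $x$. By \eqref{E: descent}, this is a finite limit of complexes $\Gamma(F_J;\cP_p)$, where $t<J$ and $F_J$ is the fiber of $L_{tJ}(\X)\to\X_t$. The Serre spectral sequence shows that $F_J$ has finite dimensional cohomology in each degree. By induction, the coefficients have constant cohomology sheaves of finite rank, in degrees $\ge0$. This proves the claim.
\end{proof}

We study Deligne algebras by removing a minimal element $z\in\Sigma$. Write
$$\hat A=c_zA,\qquad A_V=\ell_zA,\qquad A_N=\ell_zc_zA.$$
Geometrically these correspond to a neighborhood of the stratum $z$, to its complement, and to the deleted neighborhood. The last two are constant in $z$, so we may also regard them as perverse algebras over $P-\{z\}$.

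\begin{lemma}\label{L: remove}
Let $A$ be a Deligne algebra.
\begin{enumerate}
\item $\hat A=A^{\{z\}}$.
\item $A_V$ and $A_N$ are Deligne algebras over $P-\{z\}$. For a nonempty chain $I\subset P-\{z\}$ we have $(A_V)^I=A^I$, while $(A_N)^I$ is $A^{zI}$ if $z<I$ and is zero otherwise.
\item The diagrams $CA_V$ and $CA_N$ on $\sd P$ are right Kan extended from $\sd(P-\{z\})$. The diagram $C\hat A$ is right Kan extended from the chains containing $z$, on which it agrees with $CA$.
\item For each of $T=A,\hat A,A_V,A_N$, the map $T_0\to\lim CT$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $K(\{z\})$ are exactly those incomparable with $z$. So statement 1 is (D1) with $s=z$.

The formulas in 2 follow by commuting the operations. If $z\not<I$, then $I$ contains an element $t$ incomparable with $z$, and $c_t\hat A=0$ by 1. These formulas give (D2). Condition (D1) for $A_V$ follows from (D1) for $A$ by applying $\ell_z$. For $A_N$, use the subset $J\cup\{z\}$ if $z<s$, and note that $c_sA_N=0$ otherwise.

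The diagrams $CA_V$ and $CA_N$ vanish on the chains containing $z$, which gives the first part of 3. For the second, $C_I\hat A$ is $C_{I\cup\{z\}}A$ if $I\cup\{z\}$ is a chain, and it is zero otherwise.

We prove 4 by induction on $P$, the case $P=\{u\}$ being trivial. For $A_V$ and $A_N$ it follows from 2 and 3. For $\hat A$, statement 3 identifies the limit with $C_{\{z\}}A$, which is $\hat A_0$ by 1. For $A$ it then follows from \eqref{E: fracture}.
\end{proof}

The next lemma says that the filtration in the direction $z$ is forced by its two ends.

\begin{lemma}\label{L: forced}
For Deligne algebras $A'$ and $A$, evaluation at the zero perversity gives a cartesian square of spaces of algebra maps
\begin{equation}\label{E: square}
\begin{CD}
\Map(\hat A',\hat A)@>>>\Map(\hat A',A_N)\\
@VVV@VVV\\
\Map(\hat A'_0,\hat A_0)@>>>\Map(\hat A'_0,(A_N)_0).
\end{CD}
\end{equation}
\end{lemma}

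\begin{proof}
Put $\Lambda=\hat A'_0$ and fix an algebra map $\Lambda\to\hat A_0$. Then $\hat A'$, $\hat A$, and $A_N$ are algebras in the category $\mathcal M$ of functors from $\Pi$ to $\Lambda$-modules. The fibers of the vertical maps are the spaces of algebra maps in $\mathcal M$, so we must show that these fibers agree.

Let $\Lambda\langle q\rangle\in\mathcal M$ be free on one generator in perversity $q$. Let $\mathcal G\subset\mathcal M$ be generated under colimits and extensions by the objects $\Lambda\langle q\rangle[-i]$ with $i\le q(z)$. It is the connective part of a t-structure \cite[Proposition 1.4.4.11]{HA}. Its right orthogonal consists of the objects $G$ such that $H^i(G_q)=0$ for all $i\le q(z)$. Since $\Lambda\langle q\rangle\otimes\Lambda\langle q'\rangle=\Lambda\langle q+q'\rangle$, the subcategory $\mathcal G$ contains the unit and is closed under tensor products. So the coreflection $\tau_{\mathcal G}$ is also a coreflection on algebras.

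We claim that $\hat A'\in\mathcal G$. By (D2) for the chain $\{z\}$, the module $\hat A'_p$ is a finite iterated extension of modules $\Lambda[-i]$ with $i\le p(z)$. If $G$ is right orthogonal to $\mathcal G$, then $\Map(\hat A'_p,G_q)$ is therefore contractible for all $p\le q$. Hence $\Map(\hat A',G)$ is contractible, which proves the claim.

Next let $G$ be the cofiber of $\hat A\to A_N$. By (D2) again, $G_q$ is a sequential colimit of finite iterated extensions of modules $\hat A_0[-i]$ with $i>q(z)$. Since $\hat A_0$ has no negative cohomology, $G$ is right orthogonal to $\mathcal G$. Thus $\tau_{\mathcal G}\hat A\to\tau_{\mathcal G}A_N$ is an equivalence. As $\hat A'\in\mathcal G$, the two spaces of algebra maps out of $\hat A'$ agree.
\end{proof}

\begin{theorem}\label{T: faithful}
The functor $C$ is fully faithful on Deligne algebras.
\end{theorem}

\begin{proof}
Call a pair $(S,T)$ of perverse algebras \emph{good} if $\Map(S,T)\to\Map(CS,CT)$ is an equivalence. We show that every pair $(A',A)$ of Deligne algebras is good, by induction on $P$. If $P=\{u\}$, then $C$ is the identity. Otherwise choose $z$ as above. By \eqref{E: fracture}, and because $C$ preserves pullbacks, it suffices to treat the targets $A_V$, $A_N$, and $\hat A$.

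Let $T$ be $A_V$ or $A_N$, and let $S$ be $A'$ or $\hat A'$. Since $T$ is constant in $z$, we have $\Map(S,T)=\Map(\ell_zS,T)$. By Lemma \ref{L: remove}(3), the space $\Map(CS,CT)$ can be computed on $\sd(P-\{z\})$, where $CS$ agrees with $C\ell_zS$. Both $\ell_zS$ and $T$ are Deligne algebras over $P-\{z\}$. So $(S,T)$ is good by induction.

For the target $\hat A$, we have $\Map(A',\hat A)=\Map(\hat A',\hat A)$. Lemma \ref{L: remove}(3) gives the corresponding statement after applying $C$. So it remains to show that $(\hat A',\hat A)$ is good. The functor $C$ and the natural map $T_0\to\lim CT$ carry the square \eqref{E: square} to the square
$$\begin{CD}
\Map(C\hat A',C\hat A)@>>>\Map(C\hat A',CA_N)\\
@VVV@VVV\\
\Map(\lim C\hat A',\lim C\hat A)@>>>\Map(\lim C\hat A',\lim CA_N).
\end{CD}$$
By Lemma \ref{L: remove}, the upper left space consists of the maps of diagrams $C_{zI}A'\to C_{zI}A$ indexed by $I\in\sd_+(P_{>z})$. The upper right space consists of the same maps indexed by $I\in\sd(P_{>z})$. The first poset is obtained from the second by adding an initial object, and the values of the two diagrams there are $\lim C\hat A'$ and $\lim C\hat A$. Hence this square is cartesian.

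The map between the two squares is an equivalence on the bottom rows by Lemma \ref{L: remove}(4). It is an equivalence at the upper right because $(\hat A',A_N)$ is good. By Lemma \ref{L: forced}, it is therefore an equivalence at the upper left.
\end{proof}

\section{Rational homotopy theory}\label{S: rational}

We use Sullivan's theorem in the form given by Bousfield and Gugenheim \cite{Su,BG}. The functors $C^*(-;\Q)$ and $\Map(-,\Q)$ are inverse contravariant equivalences between connected nilpotent rational spaces of finite rational type and cohomologically connected cdgas with minimal models of finite type. The equivalence extends to finite disjoint unions and finite products, including empty ones.

\begin{definition}\label{D: rational}
A stratified homotopy type is \emph{rational} if it is normal, its strata are simply connected, and each $L_I$ is a finite disjoint union of nilpotent rational spaces of finite rational type. A Deligne algebra $A$ over $\Q$ is of \emph{Sullivan type} if it satisfies the following conditions.
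\begin{enumerate}
\item Each $C_IA$ is a finite product of cohomologically connected cdgas with minimal models of finite type.
\item For each $s\in P$ we have $H^0(C_{\{s\}}A)=\Q$ and $H^1(C_{\{s\}}A)=0$.
\item If $\max I=t=\min J$, then $C_IA\otimes_{C_{\{t\}}A}C_JA\to C_{I\cup J}A$ is an equivalence.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Theorem \ref{T: rational}]
Let $\X$ be rational. Then $A(\X)$ is a Deligne algebra by Proposition \ref{P: is deligne}. It is of Sullivan type by Theorem \ref{T: links}; condition 3 is the Eilenberg--Moore theorem applied to \eqref{E: segal}.

If $\Y$ is also rational, consider the maps
$$\Map(\X,\Y)\to\Map(A(\Y),A(\X))\to\Map\big(C^*(L(\Y)),C^*(L(\X))\big).$$
The second is an equivalence by Theorems \ref{T: faithful} and \ref{T: links}. The composite is an equivalence because $L$ is fully faithful and $C^*$ is fully faithful on the spaces involved. So $A$ is fully faithful.

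Conversely, let $A$ be of Sullivan type, and put $L_I=\Map(C_IA,\Q)$. Then $C^*(L_I)\simeq C_IA$, naturally in $I$. Condition 3 gives the Segal condition, so $L=L(\X)$ for a stratified homotopy type $\X$. Its strata are simply connected by condition 2.

We check that $\X$ is normal. Fix $s\in\Sigma$, and let $N$ be the classifying space of the category of noninvertible arrows with source in $\X_s$. This category is a stratified homotopy type over $P_{>s}$ with links $L_{sI}$. By \eqref{E: descent},
$$C^*(N)\simeq\lim_{I\in\sd(P_{>s})}C_{sI}A.$$
Use Lemma \ref{L: remove}(2) to remove the elements of $K(\{s\})$ one at a time, and then apply Lemma \ref{L: remove}(4) with $z=s$. This identifies the limit with $(\ell_sA^{\{s\}})_0$. By (D2), the cofiber of $C_{\{s\}}A\to(\ell_sA^{\{s\}})_0$ lies in positive degrees. Therefore $H^0(N;\Q)=\Q$, and $N$ is connected. The local links are the fibers of $N\to\X_s$, and they are connected because $\X_s$ is simply connected.

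Thus $\X$ is rational. The Deligne algebras $A$ and $A(\X)$ have equivalent images under $C$, so they are equivalent by Theorem \ref{T: faithful}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C: maps}]
By Proposition \ref{P: is deligne} and Theorems \ref{T: faithful} and \ref{T: links}, the left side is the space of maps of diagrams $C^*(L(Y);k)\to C^*(L(X);k)$. By adjunction this is the space of maps from $L(X)$ to the diagram $I\mapsto\Map(C^*(L_I(Y);k),k)$. That diagram is $L(Y)_k$, by \cite{BG} for $k=\Q$ and by \cite{M1} for $k=\Fb_p$.
\end{proof}

\appendix

\section{A natural form of Mandell's retraction}\label{S: appendix}

Mandell \cite{M2} constructs a retraction on sets of homotopy classes. Proposition \ref{P: retraction} asks for one that is coherently natural in $Y$, so we go through the arithmetic square argument with this in mind. Since $\Z$ has no nontrivial idempotents, $Y\mapsto Y(\Z)$ preserves finite disjoint unions. We may therefore assume that $Y$ is connected.

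The functor $S\mapsto Y(S)$ is defined on all $E_\infty$ $\Z$-algebras and preserves limits. We use four known facts, for $Y$ connected, nilpotent, and of finite type.
\begin{enumerate}
\item[(a)] The map $Y\to Y(\Fb_p)$ is $p$-completion \cite{M1}.
\item[(b)] For the Witt vectors $W(\Fb_p)$, the map $Y(W(\Fb_p))\to Y(\Fb_p)$ is an equivalence. Indeed, $W(\Fb_p)$ is a limit of square-zero extensions, and the cotangent complex of $C^*(Y;\mathbb F_p)$ over $\mathbb F_p$ vanishes \cite{M2}, \cite[Section 2.4]{DAG}.
\item[(c)] If $S$ is a commutative $\Q$-algebra and $G$ is cyclic, then $K(G,n)(S)\simeq K(G\otimes S,n)$, since $C^*(K(G,n);\Q)$ is a free algebra. For $G=\Z$ the equivalence is given by evaluation on the fundamental class.
\item[(d)] The space $Y$ is the limit of a tower that starts at a point and in which $Y_{j+1}$ is the fiber of a map $Y_j\to K(G_j,n_j)$, with $G_j$ cyclic, $n_j\ge2$, and $n_j\to\infty$. By the Eilenberg--Moore theorem, $Y\mapsto Y(S)$ preserves these fiber sequences and this limit.
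\end{enumerate}

\begin{proof}[Proof of Proposition \ref{P: retraction}]
Put $W=\prod_pW(\Fb_p)$, with Frobenius automorphism $\varphi$, and put $\Af=\hat\Z\otimes\Q$. Since $\varphi-1$ is surjective on $W$ with kernel $\hat\Z$, the homotopy fixed points are
$$W^{h\varphi}=\hat\Z,\qquad (W\otimes\Q)^{h\varphi}=\Af.$$

Let $\hat Y=Y(W)$. By (a) and (b), $Y\to\hat Y$ is the product of the $p$-completions, which is the localization with respect to mod $p$ homology for all $p$. This map is $\varphi$-invariant, so the universal property of the localization naturally trivializes the action of $\varphi$ on $\hat Y$. Hence $Y(\hat\Z)=\hat Y^{h\varphi}$ is naturally the free loop space $\hat Y^{S^1}$. The map $e:Y(\hat\Z)\to\hat Y$ induced by $\hat\Z\to W$ becomes evaluation at the base point. Using the constant loops, define
$$g:\hat Y\to Y(\hat\Z)\to Y(\Af).$$

We claim that the map $Y(\hat\Z)\to Y(\Af)$ is naturally homotopic to $ge$. The equivariant map $\hat Y\to Y(W\otimes\Q)$ factors through $g$, where $\varphi$ acts trivially on $Y(\Af)$. Taking homotopy fixed points expresses $Y(\hat\Z)\to Y(\Af)$ as the composite
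$$\hat Y^{S^1}\xrightarrow{g}Y(\Af)^{S^1}=Y(\Af^{S^1})\xrightarrow{m_*}Y(\Af).$$
Here $m:\Af^{S^1}\to(W\otimes\Q)^{h\varphi}=\Af$ is a map of $\Af$-algebras that does not depend on $Y$. The algebra $\Af^{S^1}$ is free on one generator of degree one, and $H^1(\Af)=0$. So $m$ is homotopic to evaluation at the base point. Fixing one such homotopy proves the claim.

Since $\Z=\hat\Z\times_\Af\Q$, the claim gives a natural map
$$r':Y(\Z)=Y(\hat\Z)\times_{Y(\Af)}Y(\Q)\longrightarrow\hat Y\times_{Y(\Af)}Y(\Q).$$
We show that $r'\eta$ is an equivalence. By (d), it suffices to treat $Y=K(G,n)$ with $G$ cyclic and $n\ge2$. If $G$ is finite, then $\hat Y=Y$, while $Y(\Af)$ and $Y(\Q)$ are contractible by (c). If $G=\Z$, evaluation on the fundamental class factors $g$ as
$$\hat Y\to K(\hat\Z,n)\to K(\Af,n).$$
The first map is a map under $K(\Z,n)$ between two models of its completion, so it is the standard identification. The assertion now follows from the exact sequence $0\to\Z\to\hat\Z\oplus\Q\to\Af\to0$.

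Put $r=(r'\eta)^{-1}r'$. Then $r\eta\simeq\mathrm{id}$. By construction, the composite of $r$ with $Y\to\hat Y$ is the map $Y(\Z)\to Y(W)$. Projecting to $Y(\Fb_p)$ gives the last assertion of the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMR} D. Ayala, A. Mazel-Gee, and N. Rozenblyum, \emph{Stratified noncommutative geometry}, Mem. Amer. Math. Soc. 297 (2024).

\bibitem{BGH} C. Barwick, S. Glasman, and P. Haine, \emph{Exodromy}, arXiv:1807.03281.

\bibitem{Be} A. Beilinson, \emph{Residues and adeles}, Funct. Anal. Appl. 14 (1980), 34--35.

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BG} A. K. Bousfield and V. K. A. M. Gugenheim, \emph{On PL de Rham theory and rational homotopy type}, Mem. Amer. Math. Soc. 8 (1976), no. 179.

\bibitem{CC} D. Chataur and J. Cirici, \emph{Sheaves of E-infinity algebras and applications to algebraic varieties and singular spaces}, Trans. Amer. Math. Soc. 375 (2022).

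\bibitem{CST1} D. Chataur, M. Saralegi-Aranguren, and D. Tanr\'e, \emph{Intersection cohomology, simplicial blow-up and rational homotopy}, Mem. Amer. Math. Soc. 254 (2018), no. 1214.

\bibitem{CST2} D. Chataur, M. Saralegi-Aranguren, and D. Tanr\'e, \emph{Blown-up intersection cochains and Deligne's sheaves}, Geom. Dedicata 204 (2020).

\bibitem{Do} S. Douteau, \emph{Homotopy theory of stratified spaces}, Algebr. Geom. Topol. 21 (2021).

\bibitem{DW} S. Douteau and L. Waas, \emph{From homotopy links to stratified homotopy theories}, arXiv:2112.02394.

\bibitem{Dr} E. Dror, \emph{A generalization of the Whitehead theorem}, Lecture Notes in Math. 249, Springer, 1971.

\bibitem{Fr} G. Friedman, \emph{Intersection homology with general perversities}, Geom. Dedicata 148 (2010), 103--135.

\bibitem{FM} G. Friedman and J. E. McClure, \emph{Intersection homology duality and pairings: singular, PL, and sheaf-theoretic}, Algebr. Geom. Topol. 21 (2021).

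\bibitem{Go} M. Goresky, \emph{Intersection homology operations}, Comment. Math. Helv. 59 (1984), 485--505.

\bibitem{GM1} M. Goresky and R. MacPherson, \emph{Intersection homology theory}, Topology 19 (1980), 135--162.

\bibitem{GM2} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983), 77--129.

\bibitem{GP} O. Gwilliam and D. Pavlov, \emph{Enhancing the filtered derived category}, J. Pure Appl. Algebra 222 (2018).

\bibitem{Ho} M. Hovey, \emph{Intersection homological algebra}, Geom. Topol. Monogr. 16 (2009), 133--150.

\bibitem{DAG} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{M1} M. A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001), 43--94.

\bibitem{M2} M. A. Mandell, \emph{Cochains and homotopy type}, Publ. Math. Inst. Hautes \'Etudes Sci. 103 (2006), 213--246.

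\bibitem{PT} M. Porta and J.-B. Teyssier, \emph{Topological exodromy with coefficients}, arXiv:2211.05004.

\bibitem{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. 47 (1977), 269--331.

\end{thebibliography}

\end{document}
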